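\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\p{\partial}
\newcommand\R{{\mathbb R}}
\newcommand\cK{{\cal K}}
\newcommand\cT{{\cal T}}
\newcommand\cH{{\cal H}}
\newcommand\cV{{\cal V}}
\newcommand\ep{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\one{{\bf 1}}
\newcommand\re{\mathop{\rm Re}}
\newcommand\im{\mathop{\rm Im}}
\newcommand\Op{\mathop{\rm Op}\nolimits}
\newcommand\dist{\mathop{\rm dist}}
\newcommand\pf[1]{\medskip\noindent{\sl Proof of #1}\par\nopagebreak\smallskip}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Quasilinear Schr\"odinger flows\\ with trapped bicharacteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
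\begin{document}
\maketitle
\tableofcontents

\section{INTRODUCTION}

This paper is concerned with the initial value problem (IVP) for quasilinear
Schr\"odinger equations
\begin{equation}\label{ivp}
\left\{\begin{array}{l}
\displaystyle i\p_tu+\sum_{j,l=1}^n a_{jl}(x,u,\nabla u)\,\p_{x_j}\p_{x_l}u=F(x,u,\nabla u),\\
u(x,0)=u_0(x),
\end{array}\right.
\end{equation}
where $x\in\R^n$, $n\ge2$, and $A=(a_{jl})$ is real, symmetric and positive
definite. The functions $A$ and $F$ are smooth in the real sense, so they may
depend on $\bar u$ and $\nabla\bar u$. No symmetry or Hamiltonian structure is
imposed.

Our purpose is to solve (\ref{ivp}) for large data whose metric
$A_0(x)=A(x,u_0,\nabla u_0)$ has trapped geodesics. The main result is Theorem
\ref{main} in Section \ref{secN}; see also Proposition \ref{example}.

The difficulty in (\ref{ivp}) comes from the first order terms of the linearized
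equation
\begin{equation}\label{lin}
Lv\equiv i\p_tv+\nabla\cdot(A\nabla v)+b\cdot\nabla v+cv
+\tilde b\cdot\nabla\bar v+\tilde c\,\bar v=f .
\end{equation}
A wave of high frequency follows the bicharacteristic flow $\Phi^\tau$ of
$A\xi\cdot\xi$, and its amplitude is multiplied by
\begin{equation}\label{factor}
k_\tau(x,\xi)=\exp\Big(\int_0^\tau\beta(\Phi^{\sigma}(x,\xi))\,d\sigma\Big),
\qquad \beta(x,\xi)=-\re b(x)\cdot\xi .
\end{equation}
S. Mizohata \cite{Mi} for $A=I$, and W. Ichinose \cite{Ic} for variable $A$,
proved that $k_\tau$ must be bounded if (\ref{lin}) is well posed in $L^2$. In the
other direction, a bounded $k_\tau$ can be used as an integrating factor. This
idea appears in the work of N. Hayashi and T. Ozawa \cite{HO}, of W. Craig,
T. Kappeler and W. Strauss \cite{CKS}, and of S. Doi \cite{Do1}. It was carried
out for nondegenerate $A$ by C. E. Kenig, G. Ponce, C. Rolvung and L. Vega
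\cite{KPRV1}, who integrate along a flow which has been made free at infinity.
Their paper is the starting point of the present one.

Local well-posedness of (\ref{ivp}) for large data was proved by Kenig, Ponce and
Vega \cite{KPV}, and extended to ultrahyperbolic operators in \cite{KPRV2}. The
regularity and decay required of the data were much reduced by J. Marzuola,
J. Metcalfe and D. Tataru \cite{MMT}, and by B. Pineau and M. Taylor \cite{PT}.
All these works assume that $A_0$ is non-trapping. On a closed geodesic $k_\tau$
is in general exponentially large, and Doi \cite{Do2} showed that trapping also
destroys the smoothing effect which the proofs use. Trapping has therefore been
regarded as an obstruction to well-posedness, see \cite{PT}. The hypothesis can be
dropped for equations with a special structure, as in the work of M. Poppenberg
\cite{Po} and of R. Feola and F. Iandoli \cite{FI}. For general nonlinearities we
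know of no existence theorem, in spaces of sm0oth non-analytic functions, which
allows even one trapped geodesic.

We shall show that non-trapping is not necessary. {\em The IVP (\ref{ivp}) is
locally well posed for smooth decaying data if the trapped set of $A_0$ is
hyperbolic and the topological pressure of $\beta-\frac12\log J$ on it is
negative.} Here $J$ is the unstable Jacobian of the flow. For the model equation
\begin{equation}\label{model}
i\p_tu+(1+|u|^2)\Delta u=F(u,\nabla u),
\end{equation}
with an arbitrary $F$ vanishing to second order, this gives a nonempty open set of
data which have closed geodesics and for which the problem is well posed.

To see why such a result can hold, consider a wave of frequency $\lambda$ on a
closed geodesic. In unit time it makes about $\lambda$ turns, so (\ref{factor})
predicts a growth $e^{c\lambda}$. If the geodesic is hyperbolic, however, the wave
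is also stretched, and the part which stays near the geodesic has amplitude only
$k_\tau J_\tau^{-1/2}$. The rest escapes and is not amplified again. So the
integrating factor need not be bounded. It is enough that a suitable average of it
over phase space decays. The price is the loss of a fixed number of derivatives.

Pressure conditions of this kind go back to M. Ikawa \cite{Ik} and to P. Gaspard
and S. Rice \cite{GR}. S. Nonnenmacher and M. Zworski \cite{NZ}, using the
dispersive estimates introduced by N. Anantharaman \cite{An}, proved that they give
a gap for resonances, and E. Schenck \cite{Sc} included a damping term. Smoothing
and Strichartz estimates in the presence of hyperbolic trapping are found in
\cite{Bu,Da,BGH}. These results concern operators which do not depend on time. They
do not apply to (\ref{ivp}), where the metric moves with the solution and its
variation is a perturbation of top order.

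Our argument runs as follows. We write the evolution over a long but fixed interval
of the rescaled time $\tau=\lambda t$ in a basis of wave packets. The modulus of its
kernel is bounded by the transition kernel of a small random perturbation of the
flow, multiplied by the integrating factor and by the square root of a Jacobian
(Lemma \ref{noise}). Powers of this kernel are then estimated by a version of the
volume lemma of R. Bowen and D. Ruelle \cite{BR}. Only the $C^1$ distance to the
initial flow matters in this step, which is why the metric may depend on time.
Bounds for kernels in wave packet bases have been used in hyperbolic dynamics by
F. Faure and M. Tsujii \cite{FT}. Away from the trapped set the integrating factor
is bounded, as in \cite{KPRV1}, and for $|x|\gg\lambda^{1/8}$ we pass to the free
flow.

Unlike \cite{MMT,PT}, we do not aim at low regularity, and we use the ellipticity
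of $A$. We do not claim that the pressure condition is necessary.

Section \ref{secF} contains the facts about the flow, and Section \ref{secW} the
estimates for wave packets. In Section \ref{secL} we solve (\ref{lin}) with a loss
of $n+4$ derivatives. In Section \ref{secN} we solve (\ref{ivp}) by the Nash--Moser
theorem and construct the examples.

\section{THE BICHARACTERISTIC FLOW}\label{secF}

\subsection{The Trapped Set}

Throughout the paper $\kappa=16(n+3)$, $\rho=(x,\xi)$, and $\|\cdot\|$ is the $L^2$
norm or the operator norm. Let $A_0(x)$ be a real, symmetric, uniformly positive
definite matrix and $b_0(x)$ a complex vector field, with
$\la x\ra^\kappa(A_0-I)$ and $\la x\ra^\kappa b_0$ in $C_b^\infty$. Put
$$
p_0=A_0(x)\xi\cdot\xi,\qquad \beta_0=-\re b_0(x)\cdot\xi ,
$$
and let $\Phi^\tau$ be the Hamiltonian flow of $p_0$. If $m_r(x,\xi)=(x,r\xi)$,
then
\begin{equation}\label{homog}
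\Phi^\tau\circ m_r=m_r\circ\Phi^{r\tau}.
\end{equation}
Fix $a>1$ such that $2/a\le p_0\le a/2$ when $1/8\le|\xi|\le8$, and then
$\Lambda$ such that
$$
\Sigma\equiv\{1/a\le p_0\le a\}\subset\{8/\Lambda\le|\xi|\le\Lambda/8\}.
$$
The trapped set $\cK$ consists of the points of $\Sigma$ whose whole orbit is
bounded. It is compact, see the proof of Lemma \ref{chains}. Let
$\cK_1=\cK\cap\{p_0=1\}$.

\medskip
\noindent\underline{BASIC ASSUMPTION}

(a) $\cK_1$ is hyperbolic. That is, over $\cK_1$ the tangent space of $\{p_0=1\}$
has a continuous invariant splitting $E^u\oplus E^s\oplus\R H_{p_0}$ with
$$
\|d\Phi^{-\tau}|_{E^u}\|+\|d\Phi^{\tau}|_{E^s}\|\le Ce^{-c\tau},\qquad \tau\ge0 .
$$

(b) With $J_\tau=|\det(d\Phi^\tau|_{E^u})|$,
\begin{equation}\label{pressure}
{\rm Pr}\equiv\sup_\mu\Big\{{\rm h}_\mu(\Phi^1)
+\int\Big(\beta_0-\frac12\log J_1\Big)d\mu\Big\}<0 .
\end{equation}
Here $\mu$ runs over the invariant probability measures on $\cK_1$, and
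${\rm h}_\mu$ is the entropy. The assumption is understood to hold when $\cK$ is
empty.

\begin{lemma}\label{flip}
If $(A_0,b_0)$ satisfies the basic assumption, so does $(A_0,-b_0)$.
\end{lemma}

\pf{Lemma \ref{flip}}
The map $m_{-1}$ conjugates $\Phi^\tau$ to $\Phi^{-\tau}$ and changes the sign of
$\beta_0$. It preserves entropy. It also preserves $\int\log J_1\,d\mu$, the sum of
the positive Lyapunov exponents, because the exponents of a symplectic flow occur
in pairs $\pm$.
\bigskip

We extend $E^u$ and $E^s$ to $\cK$ by (\ref{homog}), and set
$E^{cs}=E^s\oplus\R H_{p_0}\oplus\R\,\xi\cdot\p_\xi$. Thus
$\R^{2n}=E^u\oplus E^{cs}$ and $\dim E^u=n-1$. By (\ref{homog}), $d\Phi^\tau$ sends
$\xi\cdot\p_\xi$ to $\xi\cdot\p_\xi+\tau H_{p_0}$. Hence
\begin{equation}\label{center}
\|d\Phi^\tau|_{E^{cs}}\|\le C(1+\tau),\qquad\tau\ge0 .
\end{equation}
For a $2n\times2n$ matrix $X$ let $\delta(X)=\det(I+X^tX)^{1/2}$. This is the
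factor by which $w\mapsto(w,Xw)$ multiplies volumes. Apply Hadamard's inequality to
a basis made of singular vectors of $d\Phi^\tau|_{E^u}$ and of an orthonormal basis
of $E^{cs}$. This gives
\begin{equation}\label{hadamard}
\delta(d\Phi^\tau)\le C(1+\tau)^{n+1}J_\tau\quad\mbox{on }\cK .
\end{equation}

Fix a real radial $\chi\in C_0^\infty(|\xi|<2\Lambda)$, $0\le\chi\le1$, equal to
$1$ for $1/\Lambda\le|\xi|\le\Lambda$.

\begin{definition}\label{pert}
Let $0<h<1$. An $\ep_0$-perturbation is a pair of symbols
$p=\chi(\xi)A(\tau,x)\xi\cdot\xi$ and $p_1(\tau,x,\xi)$, defined for $\tau\ge0$,
with $A$ real and symmetric. They are continuous in $\tau$, their derivatives in
$(x,\xi)$ are bounded, and, with $\beta=\im p_1$,
$$
\|\la x\ra(A(\tau)-A_0)\|_{C^2}\le\ep_0,\qquad|\beta-\chi\beta_0|\le\ep_0,
$$
$$
|\p_\tau A|\le Mh,\qquad|\beta|\le M\la x\ra^{-2}.
$$
\end{definition}

Given a step length $\tau_1$, let $\Phi_j$ be the Hamiltonian flow of $p$ from time
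$j\tau_1$ to time $(j+1)\tau_1$. If $\rho(\tau)$ is the trajectory with
$\rho(j\tau_1)=\rho$, we put
\begin{equation}\label{W}
k_j(\rho)=\exp\int_{j\tau_1}^{(j+1)\tau_1}\beta(\tau,\rho(\tau))\,d\tau,
\qquad W_j=k_j\,\delta(d\Phi_j)^{1/2}.
\end{equation}
The numbers $\tau_1,\ep_1,\ep_0$ will be chosen in this order, and will depend only
on $(A_0,b_0)$. After that $h$ is taken small. The threshold for $h$ and the
constants $C$ may also depend on $M$ and on finitely many derivatives of $p$ and
$p_1$, their number being determined by $n$.

\subsection{The Average of the Integrating Factor}

By (\ref{center}) we can fix $\tau_0$ such that $\Psi=\Phi^{\tau_0}$ satisfies, on
$\cK$,
\begin{equation}\label{dom}
2\,(1+\|d\Psi|_{E^{cs}}\|)\,\|(d\Psi|_{E^u})^{-1}\|\le1 .
\end{equation}

\begin{lemma}\label{volume}
Let $\gamma>0$. For every sufficiently small $\ep>0$ there is $C$ with the
following property. Let $z_0,\dots,z_{l-1}\in\cK$, and let $\Psi_i$ be maps with
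$\|\Psi_i-\Psi\|_{C^1(B(z_i,\ep))}\le\ep$. Then the set
$$
Y=\{\zeta:\ |\Psi_{i-1}\circ\dots\circ\Psi_0(\zeta)-z_i|<\ep\ \mbox{ for }0\le i<l\}
$$
has measure at most $Ce^{\gamma l}\prod_{i<l}J_{\tau_0}(z_i)^{-1}$.
\end{lemma}

\pf{Lemma \ref{volume}}
We may assume $Y\ne\emptyset$, so that $|\Psi z_i-z_{i+1}|\le C\ep$. Let
$\pi_i$ be the projection on $E^u(z_i)$ along $E^{cs}(z_i)$, and let
${\cal C}_i=\{w:|w-\pi_iw|\le|\pi_iw|\}$. Let $X$ be any average of the matrices
$d\Psi_i$ over points of $B(z_i,\ep)$. As $\ep\to0$, both $X-d\Psi(z_i)$ and
$\pi_{i+1}X-d\Psi(z_i)\pi_i$ tend to $0$ uniformly. By (\ref{dom}), for small $\ep$
we therefore have:

(i) $X$ maps ${\cal C}_i\setminus\{0\}$ into ${\cal C}_{i+1}\setminus\{0\}$;

(ii) if $E\subset{\cal C}_i$ is a subspace of dimension $n-1$, then
$$
|\det(\pi_{i+1}X(\pi_i|_E)^{-1})|\ge e^{-\gamma}J_{\tau_0}(z_i).
$$

Intersect $Y$ with a translate of $E^u(z_0)$, and consider on this slice the map
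$\zeta\mapsto\pi_{l-1}\Psi_{l-2}\circ\dots\circ\Psi_0(\zeta)$. The difference of
two orbits starting in the slice is propagated by matrices $X$ as above. So the map
is injective, by (i). By (ii) its Jacobian is at least
$e^{-\gamma l}\prod_{i<l-1}J_{\tau_0}(z_i)$, and its image lies in a ball of radius
$C\ep$. This bounds the measure of the slice, and Fubini's theorem proves the
lemma.
\bigskip

The next result takes the place of the boundedness of the integrating factor.

\begin{proposition}\label{average}
Let $C_0\ge1$. There exist $\tau_1$ and $\ep_1>0$ such that the following holds for
all small $\ep_0$ and all $\ep_0$-perturbations. Let
$\cV=\{\dist(\rho,\cK)<2\ep_1\}$, $j\ge0$, $|\omega_i|\le\ep_0$, and define
$\zeta_{i+1}=\Phi_{j+i}(\zeta_i)+\omega_i$. Then for every $l\ge1$
\begin{equation}\label{av}
\int\prod_{i=0}^{l-1}(\one_\cV W_{j+i})(\zeta_i)\,d\zeta_0\le C\,(2C_0)^{-l}.
\end{equation}
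\end{proposition}

\pf{Proposition \ref{average}}
Assume $\cK\neq\emptyset$, and define on $\cK$
$$
\psi_\pm=\int_0^{\tau_0}\beta_0\circ\Phi^\tau\,d\tau\pm\frac12\log J_{\tau_0},
\qquad \psi_\pm^{(m)}=\sum_{i<m}\psi_\pm\circ\Psi^i .
$$
An ergodic measure of $\Psi$ is carried by a level set of $p_0$. By (\ref{homog})
and the variational principle \cite[Ch.~9]{Wa}, \cite{BR}, the topological pressure
of $\psi_-$ for $\Psi|_\cK$ is thus at most
$\tau_0a^{-1/2}{\rm Pr}\equiv-4\gamma<0$.

Take $\ep$ as in Lemma \ref{volume}, and so small that $\psi_+$ varies by at most
$\gamma$ between points at distance $\le\ep$. Let ${\cal E}\subset\cK$ be a maximal
$(m,\ep/2)$-separated set for $\Psi$. By the definition of pressure, for all large
$m$,
\begin{equation}\label{Zm}
\sum_{z\in{\cal E}}\exp\psi_-^{(m)}(z)\le e^{-3\gamma m}.
\end{equation}
We put $\tau_1=m\tau_0$, with $m$ to be fixed below.

Suppose $\zeta_0,\dots,\zeta_{l-1}\in\cV$. Choose $y_i\in\cK$ with
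$|y_i-\zeta_i|<2\ep_1$. By maximality there is $z^i\in{\cal E}$ with
$|\Psi^ry_i-\Psi^rz^i|\le\ep/2$ for $0\le r<m$. Once $m$ is fixed, we can take
$\ep_1$ and $\ep_0$ so small that two things hold.

First, $W_{j+i}(\zeta_i)$ is at most twice the corresponding quantity for
$(p_0,\beta_0)$ at $y_i$. By (\ref{hadamard}),
$$
W_{j+i}(\zeta_i)\le C_1(1+\tau_1)^ne^{\gamma m}\exp\psi_+^{(m)}(z^i),
$$
with $C_1$ independent of $m$.

Second, write $\Phi_{j+i}+\omega_i$ as the composition of $m$ flow maps over times
$\tau_0$, adding $\omega_i$ to the last one. These maps are $\ep$-close to $\Psi$
in $C^1$ near $\cK$, and the first $r$ of them take $\zeta_i$ into
$B(\Psi^rz^i,\ep)$ for $0\le r<m$.

By Lemma \ref{volume}, the set of $\zeta_0$ which lead to a given sequence
$(z^0,\dots,z^{l-1})$ is contained in a set of measure at most
$Ce^{\gamma ml}\prod_iJ_{\tau_1}(z^i)^{-1}$. Now
$J_{\tau_1}^{-1}\exp\psi_+^{(m)}=\exp\psi_-^{(m)}$. Summing over all sequences and
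using (\ref{Zm}), we bound the integral in (\ref{av}) by
$$
C\,\big(C_1(1+m\tau_0)^ne^{-\gamma m}\big)^l .
$$
It remains to fix $m$ so large that the last bracket is at most $1/(2C_0)$.
\bigskip

We apply Proposition \ref{average} with the constant $C_0=C_0(n)$ of Lemma
\ref{noise} below. This fixes $\tau_1$ and $\ep_1$.

\subsection{Chains}

Let $j_*=\lceil h^{-1/8}\rceil$ and
$\Omega=\{|x|\le h^{-1/10},\ 1/8\le|\xi|\le8\}$. A {\em chain} is a sequence
$\rho_i=(x_i,\xi_i)$, $0\le i\le j\le j_*$, such that
$$
\rho_0\in\Omega,\qquad|\rho_{i+1}-\Phi_i(\rho_i)|\le h^{2/5}.
$$

\begin{lemma}\label{chains}
There are $r_0,c_0>0$ and $l_0\ge1$ such that, for small $\ep_0$ and $h$, all
chains have the following properties. Here $Z_\pm=\{\pm x\cdot\xi>r_0\}$ and
$Z_0=\{|x\cdot\xi|\le r_0\}$.

(i) The $\rho_i$ and the trajectories from $\rho_i$ to $\Phi_i(\rho_i)$ lie in
$\Sigma$, and $|x_i|\le Ch^{-1/8}$.

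(ii) If $\rho_i\notin Z_0$, then $x_{i+1}\cdot\xi_{i+1}\ge x_i\cdot\xi_i+c_0$. If
$\rho_i\in Z_0$, then $\rho_{i+1}\notin Z_-$.

(iii) If $\rho_{i-l_0},\dots,\rho_{i+l_0}\in Z_0$, then $\dist(\rho_i,\cK)<\ep_1$.
\end{lemma}

\pf{Lemma \ref{chains}}
Along a trajectory $dp/d\tau=\p_\tau p=O(h)$, and each jump changes $p$ by
$O(h^{2/5})$. The total change is $O(h^{2/5-1/8})$, and $|p-p_0|\le C\ep_0$ near
$\Sigma$. As the speed is bounded, (i) follows.

On $\Sigma$ we have $H_p(x\cdot\xi)=2A\xi\cdot\xi-(x\cdot\nabla A)\xi\cdot\xi$,
which exceeds a positive constant for large $|x|$. A jump changes $x\cdot\xi$ by
$O(h^{2/5-1/8})$. Hence there are $r_1,c_0>0$, independent of $\ep_0$, $M$ and $h$,
such that
\begin{equation}\label{escape}
|x_i|\ge r_1\quad\Longrightarrow\quad x_{i+1}\cdot\xi_{i+1}\ge x_i\cdot\xi_i+c_0 .
\end{equation}
Choose $r_0$ so large that $|x_i|<r_1$ implies $\rho_i,\rho_{i+1}\in Z_0$. This
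gives (ii).

By (\ref{escape}), among more than $2r_0/c_0+2$ consecutive points in $Z_0$ there
is one with $|x_i|<r_1$. So every such stretch lies in a fixed set
$\{|x|\le r_2\}$. The same argument shows that the bounded orbits of $\Phi^\tau$ in
$\Sigma$ lie in $Z_0$ and in $\{|x|\le r_2\}$, so $\cK$ is compact. If (iii) failed
along a sequence with $l_0\to\infty$, $\ep_0\to0$, $h\to0$, a subsequence would
converge to a bounded two-sided orbit of $\Phi^{\tau_1}$ in $\Sigma$ through a
point outside $\cK$. This is impossible, and the lemma is proved.
\bigskip

From now on $\ep_0$ is fixed.

\section{THE EVOLUTION OF WAVE PACKETS}\label{secW}

\subsection{One Step}

We write $\Op_h$ for the semiclassical Weyl quantization, and use its standard
calculus \cite[Ch.~4]{Zw}. Each estimate of this calculus involves only finitely
many derivatives of the symbols. For $\rho=(y,\eta)$ let
$$
(\Upsilon_\rho\psi)(x)=h^{-n/4}e^{i\eta\cdot(x-y/2)/h}\,\psi\Big(\frac{x-y}{\sqrt h}\Big),
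\qquad \varphi_\rho=\Upsilon_\rho\varphi,\qquad\varphi=\pi^{-n/4}e^{-|x|^2/2}.
$$
The map $\cT w(\rho)=(2\pi h)^{-n/2}\la w,\varphi_\rho\ra$ is an isometry of
$L^2(\R^n)$ into $L^2(\R^{2n})$.

Let $(p,p_1)$ be an $\ep_0$-perturbation, and let $U(\tau,\sigma)$ be the
propagator of
\begin{equation}\label{scalar}
ih\p_\tau w=\Op_h(p+hp_1)w .
\end{equation}
Put $K_j=\cT\,U((j+1)\tau_1,j\tau_1)\,\cT^*$. The following lemma is a form of the
usual propagation of coherent states, see \cite{CR}.

\begin{lemma}\label{step}
Let $z=(\rho-\Phi_j(\rho'))/\sqrt h$ and $X=d\Phi_j(\rho')$. Then:

(i) $|K_j(\rho,\rho')|\le C_\nu h^{-n}\la z\ra^{-\nu}$ for every $\nu$. The same
holds if $(j+1)\tau_1$ is replaced by an intermediate time.

(ii) $\|K_jf\|\le\|k_jf\|+C\sqrt h\,\|f\|$.

(iii) With $c_n$ depending only on $n$,
$$
|K_j(\rho,\rho')|\le c_nh^{-n}W_j(\rho')\int_{\R^{2n}}e^{-(|w|^2+|z-Xw|^2)/2}dw
+Ch^{-n+1/2}\la z\ra^{-2n-1}.
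$$
\end{lemma}

\pf{Lemma \ref{step}}
Take $j=0$, and let $\rho_\tau$ be the trajectory starting at $\rho'$. There is a
real function $s(\tau)$, independent of $p_1$, such that
$U(\tau,0)\varphi_{\rho'}=e^{is(\tau)/h}\Upsilon_{\rho_\tau}\psi(\tau)$, where
$i\p_\tau\psi=\Op_1(q)\psi$, $\psi(0)=\varphi$, and
$$
q(w)=h^{-1}\big[p(\rho_\tau+\sqrt hw)-p(\rho_\tau)-\sqrt h\,dp(\rho_\tau)w\big]
+p_1(\rho_\tau+\sqrt hw).
$$
Uniformly in $h$, the symbol $\im q$ is bounded with all its derivatives,
$|\nabla q|\le C\la w\ra$, and the higher derivatives of $q$ are bounded. Hence the
commutator of $\Op_1(q)$ with a monomial of degree $r$ in $(x,\p_x)$ is controlled
by the monomials of degree $\le r$. By the energy inequality, this equation
propagates all Schwartz seminorms on $[0,\tau_1]$, uniformly in $h$ and $\rho'$.

Moreover, $q$ differs from $\frac12p''(\rho_\tau)w\cdot w+p_1(\rho_\tau)$ by a
symbol which is $O(\sqrt h\la w\ra^3)$ with all its derivatives. Duhamel's formula
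gives
\begin{equation}\label{gauss}
\psi(\tau)=\exp\Big(-i\int_0^\tau p_1(\sigma,\rho_\sigma)\,d\sigma\Big)\psi^0(\tau)
+O_{\cal S}(\sqrt h),
\end{equation}
where $\psi^0$ is the solution for the quadratic symbol
$\frac12p''(\rho_\tau)w\cdot w$. At $\tau=\tau_1$ the exponential has modulus
$k_0(\rho')$.

Now $|K_0(\rho,\rho')|=(2\pi h)^{-n}|\la\psi(\tau_1),\varphi^1_z\ra|$, where
$\varphi^1_z$ is the packet with $h=1$. This proves (i).

Let $K^0$ be the operator $K_0$ for $p_1=0$, which has norm at most $1$. We compare
(\ref{gauss}) for the two equations. It shows that $K_0$ equals $K^0$ composed with
multiplication by the exponential, up to a kernel
$O(h^{-n+1/2}\la z\ra^{-2n-1})$. Since $\Phi_0$ preserves volume, Schur's test
gives (ii).

Finally, the Wigner function of $\psi^0(\tau_1)$ is $\pi^{-n}e^{-|X^{-1}w|^2}$. By
Moyal's identity,
$$
|\la\psi^0(\tau_1),\varphi_z^1\ra|^2=(2/\pi)^n\int e^{-|w|^2-|z-Xw|^2}dw .
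$$
For $\theta>0$ one has
$\int e^{-\theta(|w|^2+|z-Xw|^2)}dw=(\pi/\theta)^n\delta(X)^{-1}e^{-\theta Q}$, where
$Q=(I+XX^t)^{-1}z\cdot z$. Using this for $\theta=1$ and for $\theta=1/2$ we get
$$
|\la\psi^0(\tau_1),\varphi_z^1\ra|
=2^{n/2}(2\pi)^{-n}\delta(X)^{1/2}\int e^{-(|w|^2+|z-Xw|^2)/2}dw ,
$$
and (iii) follows.
\bigskip

Let $\tilde K_j$ be the operator whose kernel is $K_j(\rho,\rho')$ for
$|\rho-\Phi_j(\rho')|\le h^{2/5}$, and zero elsewhere. Put $N=n+6$. By Lemma
\ref{step} and Schur's test,
\begin{equation}\label{trunc}
\|K_j-\tilde K_j\|\le Ch^N,\qquad
\|\tilde K_jf\|\le\|k_jf\|+C\sqrt h\,\|f\|,
\end{equation}
\begin{equation}\label{LpLq}
\|\tilde K_j\|_{L^2\to L^\infty}+\|\tilde K_j\|_{L^1\to L^2}\le Ch^{-n/2}.
\end{equation}
Define
$$
G(\rho)=c'_nh^{-n}\la\rho/\sqrt h\ra^{-2n-1}\one_{\{|\rho|\le h^{3/8}\}},
$$
with $c_n'$ chosen so that $\int G\le1$. What matters in the next lemma is that
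$C_0$ does not depend on $\tau_1$.

\begin{lemma}\label{noise}
There is $C_0=C_0(n)$ such that, for any fixed $\tau_1$ and all small $h$,
$$
|\tilde K_j(\rho,\rho')|\le C_0\int G(\rho-\Phi_j(\zeta))\,W_j(\zeta)\,G(\zeta-\rho')\,d\zeta .
$$
\end{lemma}

\pf{Lemma \ref{noise}}
We may assume $|z|\le h^{-1/10}$. In the integral put $\zeta=\rho'+\sqrt hw$, and
keep only the region $|w|\le h^{-1/9}$. There
$$
(\rho-\Phi_j(\zeta))/\sqrt h=z-Xw+O(h^{1/2-2/9}).
$$
For small $h$ this vector has length at most $h^{-1/8}$, and
$W_j(\zeta)\ge W_j(\rho')/2$. So the integral is at least
$c_n''h^{-n}W_j(\rho')I(z)$, where $c_n''>0$ depends only on $n$ and
$$
I(z)=\int_{|w|\le h^{-1/9}}\la z-Xw\ra^{-2n-1}\la w\ra^{-2n-1}dw
\ge C^{-1}\la z\ra^{-2n-1}.
$$
The Gaussian integral in Lemma \ref{step} (iii) is at most a dimensional constant
times $I(z)$, plus a term which is exponentially small in $h^{-2/9}$. Since
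$C^{-1}\le W_j\le C$ and $|z|\le h^{-1/10}$, this term and the remainder in (iii)
contribute at most $h^{-n}W_j(\rho')I(z)$ when $h$ is small. The lemma follows.
\bigskip

\subsection{Many Steps}

\begin{proposition}\label{many}
Let $f_0\in L^2$ be supported in $\Omega$, and $f_{j+1}=\tilde K_jf_j$. Then, for
$j\le j_*$, the function $f_j$ is supported in $\Sigma\cap\{|x|\le Ch^{-1/8}\}$, and
$$
\|f_j\|\le Ch^{-n-1}\|f_0\|,\qquad
\|\one_{\{x\cdot\xi<c_0j_*/2\}}f_{j_*}\|\le Ch^N\|f_0\| .
$$
\end{proposition}

\pf{Proposition \ref{many}}
\underline{Step 1}. Let $\one'$ be the indicator function of
$\{\dist(\rho,\cK)<\ep_1\}$. We claim that
\begin{equation}\label{middle}
\|\one'\tilde K_{i+l-1}\one'\cdots\one'\tilde K_i\one'\|_{L^\infty\to L^1}\le C2^{-l}.
\end{equation}
Indeed, the norm is at most the integral of the product of the moduli of the
kernels over $\rho_0,\dots,\rho_l$. Apply Lemma \ref{noise} to each kernel. The new
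variables $\zeta_0,\dots,\zeta_{l-1}$ lie in $\cV$. Integrating in the $\rho$'s, we
obtain the bound
$$
C_0^l\int\prod_{r=0}^{l-1}(\one_\cV W_{i+r})(\zeta_r)
\prod_{r=0}^{l-2}(G*G)(\zeta_{r+1}-\Phi_{i+r}(\zeta_r))\,d\zeta_0\cdots d\zeta_{l-1}.
$$
Take $\zeta_0$ and $\omega_r=\zeta_{r+1}-\Phi_{i+r}(\zeta_r)$ as variables. The
Jacobian is $1$, and $G*G$ has integral at most $1$ and is supported in
$\{|\omega|\le2h^{3/8}\}$. So (\ref{middle}) follows from Proposition
\ref{average}.

\underline{Step 2}. The value of $f_j$ is an integral over chains. Lemma
\ref{chains} (i) gives the statement on the support. By Lemma \ref{chains} (ii),
each chain determines $0\le j_1\le j_2\le j+1$ such that
$$
\rho_i\in Z_-\ \mbox{ for }i<j_1,\qquad\rho_i\in Z_0\ \mbox{ for }j_1\le i<j_2,
\qquad\rho_i\in Z_+\ \mbox{ for }i\ge j_2 .
$$
Inserting the indicator functions of these sets between the operators $\tilde K_i$,
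we write $f_j=\sum f_j^{j_1,j_2}$. In each term we may also insert, at any index,
the indicator function of a set which contains all the chains involved.

For $i<j_1$ these chains satisfy $x_i\cdot\xi_i\le-c_0(j_1-1-i)$, and for $i\ge j_2$
they satisfy $x_i\cdot\xi_i\ge c_0(i-j_2)$. Since $k_i\le\exp(C\la x\ra^{-2})$,
(\ref{trunc}) shows that the factors with these indices have total norm at most
$$
\prod_{r=0}^{j_*}\Big(e^{C(1+r)^{-2}}+C\sqrt h\Big)^2\le C .
$$
For $j_1+l_0\le i<j_2-l_0$ we may insert $\one'$, by Lemma \ref{chains} (iii). If
$j_2-j_1>2l_0+1$, we use (\ref{middle}) on this stretch, (\ref{LpLq}) for the two
adjacent factors, and the $L^2$ bound for the at most $2l_0$ remaining ones.
Otherwise we use the $L^2$ bound only. In both cases
\begin{equation}\label{piece}
\|f_j^{j_1,j_2}\|\le Ch^{-n}2^{-(j_2-j_1)}\|f_0\| .
\end{equation}
Summing gives the first estimate.

Since $x_0\cdot\xi_0\ge-8h^{-1/10}$, only terms with $j_1\le Ch^{-1/10}$ occur. For
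$j=j_*$, the terms with $j_2\le j_*/2$ are supported in
$\{x\cdot\xi\ge c_0j_*/2\}$. The others have $j_2-j_1\ge j_*/4$, and are
exponentially small by (\ref{piece}). This completes the proof.

\section{LINEAR EQUATIONS}\label{secL}

Let $L$ be as in (\ref{lin}), with coefficients defined for $0\le t\le T\le1$ and
with $A$ real and symmetric. Write $L=i\p_t+\Delta+V$. The operator $V$ is real
linear and of order two. We write it in nondivergence form, and denote its
coefficients by $\alpha$. We assume that
$\la x\ra^\kappa\alpha\in C^{N_0}([0,T]:C_b^\infty)$, where $N_0=N_0(n)$ is large,
and that
\begin{equation}\label{size}
|\p_t^j\p_x^\gamma\alpha|\le M\la x\ra^{-\kappa}\quad\mbox{for }j+|\gamma|\le N_0,
\end{equation}
\begin{equation}\label{close}
\sup_t\Big(\|\la x\ra(A(t)-A_0)\|_{C^2}+\|\re(b(t)\mp b_0)\|_{L^\infty}\Big)<\ep_* .
\end{equation}
Here $(A_0,b_0)$ satisfies the basic assumption, and (\ref{close}) is to hold for
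one of the two signs. We take $\ep_*=\ep_0/(4\Lambda)$, where $\ep_0$ serves for
both $b_0$ and $-b_0$, see Lemma \ref{flip}. Constants may depend on $A_0$, $b_0$
and $M$. We also put $[L]_r=\max_\alpha\sup_t\|\alpha(t)\|_{C^r}$.

The formal adjoint $L^*$ for the product $\re\la\cdot,\cdot\ra$ has the form
(\ref{lin}), with $-\bar b$ in place of $b$. The substitution
$v\mapsto\bar v(T-t)$ reverses time and conjugates the coefficients. Thus
(\ref{close}) is invariant under both operations, and (\ref{size}) loses at most
one derivative. The proofs below use at most $N_0-2$ derivatives. So they apply to
$L$ and to $L^*$, in either direction of time.

Let $S_\lambda$, $\lambda=1,2,4,\dots$, be a Littlewood--Paley decomposition. For
$\lambda\ge2$ the symbol of $S_\lambda$ is supported in
$\{\lambda/2\le|\xi|\le2\lambda\}$.

\subsection{Approximate Solutions}

\begin{proposition}\label{approx}
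Let $\lambda\ge\lambda_0$ with $\lambda_0$ large, and let $t_0\in[0,T]$. Let $g$ be
supported in $\{|x|\le\lambda^{1/10}/2\}$, with $\|g\|=1$. There is a piecewise
$C^1$ function $\phi:[t_0,T]\to L^2$, with Fourier transform supported in
$\{\lambda/\Lambda\le|\xi|\le\Lambda\lambda\}$, such that
$\sup_t\|\phi(t)\|\le C\lambda^{n+1}$ and
$$
\|\phi(t_0)-S_\lambda g\|+\sum_t\|\phi(t+)-\phi(t-)\|+\int_{t_0}^T\|L\phi\|\,dt
\le C\lambda^{-3}.
$$
\end{proposition}

\pf{Proposition \ref{approx}}
Let $h=1/\lambda$ and $t=t_0+h\tau$. We call a function {\em negligible} if its
norm is $O(h^5)$. Take radial cutoffs $\chi_1,\chi_2$ such that $\chi_1=1$ for
$4/\Lambda\le|\xi|\le\Lambda/4$, $\chi_2=1$ near the support of $\chi_1$, and
$\chi_2$ is supported in $\{1/\Lambda<|\xi|<\Lambda\}$.

\underline{Step 1}. (The conjugate terms.) Write
$h^2Lv=ih\p_\tau v-P'v-Q'\bar v$. Let $P$ and $Q$ be obtained from $P'$ and $Q'$ by
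multiplying their Weyl symbols by $\chi$. Then $Q=O(h)$. We remove $Q$ by iterating
the diagonalization of H. Chihara \cite{Ch}. For an operator $R$ write
$\bar Rf=\overline{R\bar f}$. If
\begin{equation}\label{Ptilde}
ih\p_\tau w=\tilde Pw,\qquad\tilde P=P+Q\bar R,
\end{equation}
then $y=w+R\bar w$ satisfies
$$
ih\p_\tau y-Py-Q\bar y=E\bar w,\qquad E=ih^2\p_tR-PR-R\bar P-R\bar QR-Q .
$$
Take $R=\Op_h(\chi_2\sum_{j=1}^{N}h^jr_j)$. Where $\chi_2=1$, the coefficient of
$h^j$ in the symbol of $E$ is $-2(A\xi\cdot\xi)r_j$ plus an expression in the
coefficients of $L$, in $r_1,\dots,r_{j-1}$ and in their derivatives. Since $A$ is
elliptic, we can choose the $r_j$ successively so that
$\|E\chi_1(hD)\|\le Ch^N$. Each term of $r_j$ contains a derivative of $\tilde b$
or $\tilde c$ (of order $\ge0$) as a factor. So $r_j$ and its derivatives are
$O(\la x\ra^{-\kappa})$.

The symbol of $\tilde P$ is $p+hp_1$, with
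$$
p=\chi A\xi\cdot\xi,\qquad p_1=-i\chi\,b\cdot\xi+O(h\la x\ra^{-\kappa}).
$$
We keep these symbols constant for $t>T$. By (\ref{size}) and (\ref{close}) they
form an $\ep_0$-perturbation for small $h$. Moreover
\begin{equation}\label{far}
\|(\tilde P-\Op_h(\chi|\xi|^2))\la x\ra^\kappa\|\le C .
\end{equation}

\underline{Step 2}. (The interval $0\le\tau\le j_*\tau_1$.) Let
$\tilde Rw=R(t_0)\bar w$ and $w_0=\sum_{j<N}(-\tilde R)^jS_\lambda g$. Then
$w_0+\tilde Rw_0-S_\lambda g$ is negligible. The function $\cT S_\lambda g$ is
negligible outside $\{|x|\le\frac34h^{-1/10},\ \frac14\le|\xi|\le4\}$, a set which
is invariant under $\xi\mapsto-\xi$. By pseudolocality, $\cT w_0$ is negligible
outside $\Omega$. Put $f_0=\one_\Omega\cT w_0$, let $f_j$ be as in Proposition
\ref{many}, and define
$$
w(\tau)=U(\tau,j\tau_1)\cT^*f_j,\qquad j\tau_1\le\tau<(j+1)\tau_1,\quad j<j_* .
$$
Then $\|w\|\le Ch^{-n-1}$, and $w$ solves (\ref{Ptilde}) on each interval. The jump
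at $(j+1)\tau_1$ is $\cT^*(\tilde K_j-K_j)f_j$, which is negligible by
(\ref{trunc}). By Lemma \ref{step} (i) and Lemma \ref{chains} (i),
$(1-\chi_1(hD))w$ is negligible.

\underline{Step 3}. (The free flow.) Let
$f^+=\one_{\{x\cdot\xi\ge c_0j_*/2\}}f_{j_*}$, and define
$$
w(j_*\tau_1+\sigma)=e^{i\sigma h\Delta}\cT^*f^+,\qquad\sigma\ge0 .
$$
The jump at $j_*\tau_1$ is negligible, by Proposition \ref{many}. Let
$\rho=(x',\xi')$ be in the support of $f^+$, and $x_\sigma=x'+2\sigma\xi'$. Then
$$
|x_\sigma|\ge x_\sigma\cdot\xi'/|\xi'|\ge c(h^{-1/8}+\sigma),\qquad
\big\||x-x_\sigma|^\kappa e^{i\sigma h\Delta}\varphi_\rho\big\|\le C(\sqrt h\la\sigma\ra)^\kappa .
$$
Since $\la x\ra^{-\kappa}\le C|x_\sigma|^{-\kappa}(1+|x-x_\sigma|^\kappa)$, it follows that
$\|\la x\ra^{-\kappa}e^{i\sigma h\Delta}\varphi_\rho\|\le Ch^{\kappa/8}$. The support
of $f^+$ has measure $O(h^{-n/8})$. Therefore
$$
\|\la x\ra^{-\kappa}w\|\le Ch^{\kappa/8-n/2}\|f^+\|_{L^1}\le Ch^{\kappa/8-2n-1}=Ch^5 .
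$$
Also $(1-\chi_1(hD))w$ is negligible in $H^2$, because $\hat\varphi_\rho$ is a
Gaussian. By (\ref{far}), $w$ solves (\ref{Ptilde}) up to a negligible error.

\underline{Step 4}. Put $\phi=\chi_2(hD)(w+R\bar w)$. We have seen that $w$ is
localized in frequency to the support of $\chi_1$, up to a negligible error. By the
symbolic calculus, we make only negligible errors if we commute $\chi_2(hD)$ with
$P$ and $Q$, and if we then replace $P,Q$ by $P',Q'$. Hence $h^2L\phi$ is negligible
between the jumps. The function $\phi(t_0)-S_\lambda g$ and each of the at most
$j_*$ jumps are negligible as well. This proves the proposition.

\subsection{Well-posedness with Loss of Derivatives}

\begin{theorem}\label{linear}
Assume (\ref{size}) and (\ref{close}). Let $v_0\in H^\infty$ and
$f\in C([0,T]:H^\infty)$. Then the IVP $Lv=f$, $v(0)=v_0$ has a unique solution
$v\in C^1([0,T]:H^\infty)$. With $d_s=\|v_0\|_{H^s}+\int_0^T\|f\|_{H^s}dt$, it
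satisfies for all integers $s\ge0$
\begin{equation}\label{tame}
\sup_{0\le t\le T}\|v(t)\|_{H^s}\le C_s\big(d_{s+n+4}+[L]_{s+n+6}\,d_{n+4}\big).
\end{equation}
The constant $C_s$ depends only on $s$, $A_0$, $b_0$ and $M$.
\end{theorem}

The theorem will follow from an inequality for the quantities
$$
Y_s(t)=\sup_\lambda\ \sup_{t'\le t}\ \lambda^s\|S_\lambda v(t')\| .
$$

\begin{lemma}\label{LP}
Let $\sigma\ge0$ and $s$ be integers, and let $v\in C([0,T]:H^{-\sigma})$ solve the
IVP in Theorem \ref{linear}. With $r=\max(s,0)+\sigma+n+5$,
$$
Y_s(t)\le C_{s,\sigma}\Big(d_{s+n+3}+\int_0^tY_{s-1}\,dt'
+[L]_r\int_0^t\|v\|_{H^{-\sigma}}dt'\Big).
$$
\end{lemma}

\pf{Lemma \ref{LP}}
We write $\mu\sim\lambda$ if $\lambda/(8\Lambda)\le\mu\le8\Lambda\lambda$, and put
$\Pi_\lambda=\sum_{\mu\sim\lambda}S_\mu$. Let $\Gamma_\lambda$ be the Fourier
projection on $\{\lambda/\Lambda\le|\xi|\le\Lambda\lambda\}$, or on
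$\{|\xi|\le\Lambda\}$ if $\lambda=1$. Define
$$
d(\lambda)=\|\Pi_\lambda v_0\|+\int_0^T\|\Pi_\lambda f\|\,dt,\qquad
e_\lambda=\|\Gamma_\lambda V(1-\Pi_\lambda)v\| .
$$
If $\mu\not\sim\lambda$, only the frequencies $\ge c\max(\lambda,\mu)$ of the
coefficients contribute to $\Gamma_\lambda VS_\mu v$. Its norm is then at most
$C\max(\lambda,\mu)^{-r}\mu^{\sigma+2}[L]_r\|v\|_{H^{-\sigma}}$. Summing in $\mu$,
\begin{equation}\label{elambda}
e_\lambda\le C\lambda^{\sigma+2-r}[L]_r\|v\|_{H^{-\sigma}}.
\end{equation}

We first estimate $S_\lambda v$ locally. Fix $t$, and apply Proposition
\ref{approx} to $L^*$, backward from time $t$. Between the jumps of $\phi$,
$$
\frac d{dt'}\re\la iv,\phi\ra=\re\la f,\phi\ra-\re\la v,L^*\phi\ra .
$$
In the last term write $v=\Pi_\lambda v+(1-\Pi_\lambda)v$. In view of the Fourier
support of $\phi$, the second part contributes
$\re\la V(1-\Pi_\lambda)v,\phi\ra$, and the jumps of $\phi$ are paired only with
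$\Pi_\lambda v$. Integrating and taking the supremum over $g$, we get
\begin{equation}\label{local}
\|S_\lambda v(t)\|_{L^2(|x|\le\lambda^{1/10}/2)}
\le C\lambda^{n+1}\Big(d(\lambda)+\int_0^te_\lambda\,dt'\Big)
+C\lambda^{-3}\sup_{t'\le t}\|\Pi_\lambda v(t')\| .
\end{equation}
For $\lambda<\lambda_0$ this is trivially true, because of the last term.

Next, $(i\p_t+\Delta)v=f-Vv$, so
\begin{equation}\label{global}
\|S_\lambda v(t)\|\le Cd(\lambda)
+C\int_0^t\Big(e_\lambda+\sum_{\mu\sim\lambda}\|VS_\mu v\|\Big)dt' .
\end{equation}
By (\ref{size}) and Bernstein's inequality with the weight $\la x\ra^{-\kappa}$,
$$
\|VS_\mu v\|\le C\mu^2\|\la x\ra^{-\kappa}S_\mu v\|
\le C\mu^2\|S_\mu v\|_{L^2(|x|\le\mu^{1/10}/2)}+C\mu^{-1}\|S_\mu v\| .
$$
We insert (\ref{local}) and (\ref{elambda}) in (\ref{global}) and multiply by
$\lambda^s$. The lemma follows.

\pf{Theorem \ref{linear}}
Let $v\in C([0,T]:H^{-\sigma})$ be a solution. Then $Y_{-\sigma}(T)<\infty$. By
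Lemma \ref{LP} and induction, $Y_s(T)<\infty$ for all $s$. By the equation,
$v\in C^1([0,T]:H^\infty)$.

Now take $\sigma=0$, and note that $Y_{s-1}\le Y_s$ and $\|v\|_{H^s}\le CY_{s+1}$.
For $s=1$ we have $[L]_r\le CM$, and Gronwall's inequality gives
$\sup_t\|v\|\le CY_1(T)\le Cd_{n+4}$. Inserting this in the inequality for
$Y_{s+1}$ and using Gronwall's inequality again, we obtain (\ref{tame}). This also
proves uniqueness.

For existence, let $\phi\in C^1([0,T]:H^\infty)$ with $\phi(T)=0$. The estimate just
proved, applied to $L^*$, gives
$\sup_t\|\phi\|\le C\int_0^T\|L^*\phi\|_{H^{n+4}}dt$. Hence
$$
L^*\phi\longmapsto\re\la iv_0,\phi(0)\ra+\int_0^T\re\la f,\phi\ra\,dt
$$
is well defined and bounded on a subspace of $L^1([0,T]:H^{n+4})$. The Hahn--Banach
theorem yields a weak solution $v\in L^\infty([0,T]:H^{-n-4})$. By the equation it
lies in $C([0,T]:H^{-n-6})$, and so it is smooth by the first paragraph. The proof
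is complete.

\begin{remark}
{\rm Some loss in (\ref{tame}) is unavoidable. Suppose $A_0$ has a closed geodesic
and satisfies the basic assumption with $b_0=0$, as the metrics of subsection
\ref{subex} do. The assumption persists for all small $b_0$, and we can choose
$b_0\in C_0^\infty$ so that $\beta_0$ has a positive integral over that geodesic.
Then (\ref{factor}) grows exponentially. The linear problem is ill posed in $L^2$
by \cite{Ic}, and well posed in $H^\infty$ by Theorem \ref{linear}.}
\end{remark}

\section{NONLINEAR EQUATIONS}\label{secN}

\subsection{The Initial Value Problem}

Write $z=(z_0,z_1,\dots,z_n)\in{\mathbb C}^{n+1}$ for the variables $(u,\nabla u)$.
We make the following hypotheses on (\ref{ivp}).

(H1) $A(x,z)$ and $F(x,z)$ are smooth. For $z$ in a bounded set, all their
derivatives are bounded and $A$ is real, symmetric and uniformly positive definite.

(H2) $A(x,0)-I$, $F(x,0)$, $\p_zF(x,0)$ and $\p_{\bar z}F(x,0)$ are Schwartz
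functions of $x$.

Let $\cH^m=\{u:\la x\ra^\kappa u\in H^m\}$, with the norm
$\|\la x\ra^\kappa u\|_{H^m}$, and $\cH^\infty=\bigcap_m\cH^m$. The linearization
of (\ref{ivp}) at $u$ is an operator $L_u$ of the form (\ref{lin}). Its principal
coefficient is $A(x,u,\nabla u)$, and
\begin{equation}\label{bu}
b_m=\sum_{j,l}(\p_{z_m}a_{jl})\,\p_{x_j}\p_{x_l}u-\p_{z_m}F
-\sum_j\p_{x_j}\big[a_{jm}(x,u,\nabla u)\big],\qquad m=1,\dots,n .
\end{equation}
We denote by $A_0$ and $b_0$ these coefficients for $u=u_0$.

\begin{theorem}\label{main}
Assume (H1) and (H2). Let $u_0\in\cH^\infty$, and suppose that $(A_0,b_0)$
satisfies the basic assumption. Then there exist $T>0$ and a neighborhood
${\cal U}$ of $u_0$ in $\cH^\infty$ with the following properties.

(i) For each datum in ${\cal U}$, the IVP (\ref{ivp}) has a unique solution
$u\in C^\infty([0,T]:\cH^\infty)$.

(ii) The map from the datum to the solution is smooth from ${\cal U}$ into
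$C([0,T]:\cH^\infty)$.

(iii) If the datum is in ${\cal S}(\R^n)$, then
$u\in C^\infty([0,T]:{\cal S}(\R^n))$.
\end{theorem}

We use the Nash--Moser theorem in the form given by R. Hamilton
\cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. {\em Let ${\cal F}$ be a smooth tame
map from an open subset ${\cal O}$ of a tame Fr\'echet space into another such
space. Suppose that $D{\cal F}(u)$ is invertible for all $u\in{\cal O}$, and that
$(u,f)\mapsto D{\cal F}(u)^{-1}f$ is continuous and tame. Then ${\cal F}$ is locally
invertible, and the local inverses are smooth.}

\pf{Theorem \ref{main}}
For $0<T_1\le1$ consider the spaces
$$
{\cal X}=C^{N_0+1}([0,T_1]:\cH^\infty),\qquad
{\cal Y}=C^{N_0}([0,T_1]:\cH^\infty)\times\cH^\infty ,
$$
graded by the index $m$ of $\cH^m$. They are tame, as one sees from the embedding
$u\mapsto(S_\lambda\la x\ra^\kappa u)_\lambda$. Define
$$
{\cal F}(u)=\Big(i\p_tu+\sum a_{jl}(x,u,\nabla u)\p_{x_j}\p_{x_l}u-F(x,u,\nabla u),\ u(0)\Big).
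$$
By (H1), (H2) and Moser's inequalities, ${\cal F}:{\cal X}\to{\cal Y}$ is smooth and
tame. For the same reason, the coefficients $\alpha$ of $L_u$ are tame functions of
$u$ with values in $C^{N_0}([0,T_1]:\cH^\infty)$. We have
$D{\cal F}(u)v=(L_uv,v(0))$.

The equation determines the Taylor coefficients of a solution at $t=0$, and they
lie in $\cH^\infty$. Let $u^0$ be the Taylor polynomial of degree $N_0+1$. Then
${\cal F}(u^0)=(f^0,u_0)$, with $\p_t^jf^0(0)=0$ for $j\le N_0$. Fix $T_1$ so small
that $L_{u^0}$ satisfies (\ref{close}). There is a neighborhood ${\cal O}$ of $u^0$
in ${\cal X}$ on which $L_u$ satisfies (\ref{close}), and (\ref{size}) with a fixed
$M$.

Let $u\in{\cal O}$ and $(f,v_0)\in{\cal Y}$. Theorem \ref{linear} gives a unique
solution of $L_uv=f$, $v(0)=v_0$, with tame bounds in $H^s$. To recover the weights
we write
$$
v(t)=e^{it\Delta}v_0-i\int_0^te^{i(t-t')\Delta}(f-Vv)\,dt'
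$$
and use the estimates
\begin{equation}\label{free}
\|e^{it\Delta}g\|_{\cH^m}\le C_m\|g\|_{\cH^{m+\kappa}},\qquad|t|\le1,
\end{equation}
$$
\|Vv\|_{\cH^m}\le C_m\Big(M\|v\|_{H^{m+2}}+\max_\alpha\|\alpha\|_{\cH^m}\|v\|_{W^{2,\infty}}\Big).
$$
They give tame bounds for $v$ in $C([0,T_1]:\cH^m)$. The derivatives $\p_t^jv$,
$j\le N_0+1$, are then estimated from the equation, with a loss of derivatives
which does not depend on $m$. So $D{\cal F}(u)^{-1}$ exists and is tame. It is
continuous, by these bounds and the identity
$$
D{\cal F}(u)^{-1}-D{\cal F}(u')^{-1}
=D{\cal F}(u)^{-1}\big(D{\cal F}(u')-D{\cal F}(u)\big)D{\cal F}(u')^{-1}.
$$

Thus ${\cal F}$ has a smooth inverse near $(f^0,u_0)$. Let $f^T(t)=f^0(t-T)$ for
$t\ge T$, and $f^T(t)=0$ for $t<T$. Then $f^T\to f^0$ in
$C^{N_0}([0,T_1]:\cH^\infty)$ as $T\to0$. For small $T$, and for $u_1$ near $u_0$,
the function $u={\cal F}^{-1}(f^T,u_1)$ is defined. It solves (\ref{ivp}) on $[0,T]$
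with datum $u_1$, and it depends smoothly on $u_1$. By the equation it is smooth in
$t$ on $[0,T]$.

Let $u'$ be another solution with the same datum. Suppose that $u'=u$ on
$[0,t_1]$, with $t_1<T$. The difference $u'-u$ is annihilated by
$\int_0^1L_{u+\theta(u'-u)}d\theta$. At time $t_1$ this operator has the
coefficients of $L_u$. So it satisfies (\ref{close}), and (\ref{size}) for some
$M$, on a short interval after $t_1$. By Theorem \ref{linear}, $u'=u$ on this
interval. Hence $u'=u$ on $[0,T]$, and (i) and (ii) are proved.

For (iii), observe that by (H2) each term of $(i\p_t+\Delta)u$ either has a Schwartz
factor or is at least quadratic in $u$. If $\la x\ra^{\kappa'}u\in C([0,T]:H^\infty)$,
then Duhamel's formula and (\ref{free}), with $2\kappa'$ in place of $\kappa$, give
the same conclusion for the exponent $2\kappa'$. Iterating, we complete the proof
of Theorem \ref{main}.

\begin{remark}
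{\rm The substitution $u\mapsto\bar u(-t)$ preserves $A_0$ and $\re b_0$, so the
solution also exists for small negative times. Theorem \ref{main} covers in
particular semilinear equations with a fixed trapping metric $A(x)$ and an
arbitrary nonlinearity in $(u,\bar u,\nabla u,\nabla\bar u)$. If $A(x)$ satisfies the
basic assumption with $b_0=0$, and $F$ vanishes to second order at $z=0$, it
applies to all data which are small in $C^1$.}
\end{remark}

\subsection{Data with Trapped Bicharacteristics}\label{subex}

It remains to see that the basic assumption can hold on $\R^n$ with
$\cK\ne\emptyset$. We use several distant scatterers, a construction familiar from
the theory of chaotic scattering \cite{Ik,BGO}.

\begin{proposition}\label{example}
Consider (\ref{model}), with any smooth $F$ which vanishes to second order at the
origin. There is $u_0\in C_0^\infty(\R^n)$ such that $(A_0,b_0)$ satisfies the
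basic assumption and $\cK$ contains a closed orbit. Consequently (\ref{model}) is
locally well posed on a nonempty open subset of $\cH^\infty$ all of whose elements
have closed geodesics.
\end{proposition}

\pf{Proposition \ref{example}}
\underline{One scatterer}. Let $\phi\ge0$ be smooth and radial, zero for
$|x|\ge1$, and with negative radial derivative for $0<|x|<1$. For the Hamiltonian
$p=(1+\phi^2)|\xi|^2$ one has $H_p(x\cdot\xi)\ge2p$, so every ray leaves the unit
ball. Inside the ball, $\dot\xi$ points away from the origin. A ray which arrives
with direction $\omega$ and impact vector $\eta\perp\omega$, $0<|\eta|<1$, leaves
with the direction
$$
\omega'(\omega,\eta)=\cos\Theta(|\eta|)\,\omega+\sin\Theta(|\eta|)\,\eta/|\eta|
$$
and with some impact vector $\eta'(\omega,\eta)$. The function $\Theta$ is smooth
and positive on $(0,1)$, and tends to $0$ at both ends. We take $\phi$ so small that
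$\max\Theta<\pi$. The singular values of $\p_\eta\omega'$ are $|\Theta'|$ and, if
$n\ge3$, $\sin\Theta/|\eta|$. So $\p_\eta\omega'$ is invertible where
$\Theta'\ne0$.

\underline{Several scatterers}. Choose $q\ge3$ with $2\pi/q<\max\Theta$. By Sard's
theorem there are points $y_1,\dots,y_q$ in a plane, close to the vertices of a
regular $q$-gon, with the following property. For all distinct $i,j,l$, the angle
between $y_j-y_i$ and $y_l-y_j$ lies in $(0,\pi)$ and is not a critical value of
$\Theta$. Put
$$
u_0(x)=\sum_{i=1}^q\phi(x-\ell y_i),\qquad\ell\gg1 .
$$

A trapped ray visits a two-sided sequence of the balls $B(\ell y_{i_j},1)$. It
cannot return at once to the ball it came from, since $\max\Theta<\pi$. Let
$\omega_j$ be its direction after the $j$-th visit, and $\eta_j$ its impact vector
on arrival. These vectors satisfy
\begin{equation}\label{code}
\left\{\begin{array}{l}
\omega_j=\omega'(\omega_{j-1},\eta_j),\\
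\omega_j=\mbox{ the direction of }\
y_{i_{j+1}}-y_{i_j}+\ell^{-1}\big(\eta_{j+1}-\eta'(\omega_{j-1},\eta_j)\big).
\end{array}\right.
\end{equation}
Conversely, for large $\ell$ a solution of (\ref{code}) gives a trapped ray, because
no three centers are collinear.

For $\ell^{-1}=0$ the second equation determines the $\omega_j$. The first then has
finitely many solutions $\eta_j$, and at each of them $\p_\eta\omega'$ is
invertible. For large $\ell$, the impact vector of a trapped ray is close to one of
these solutions. Call this solution, together with $(i_{j-1},i_j,i_{j+1})$, the
letter of the visit. The number $n_0$ of letters does not depend on $\ell$. By the
implicit function theorem in the space of bounded sequences, for large $\ell$ each
consistent sequence of letters belongs to exactly one trapped ray.

Going periodically around the polygon, we obtain a closed orbit. Moreover, the map
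from one visit to the next is conjugate, on the trapped set, to a subshift on $n_0$
letters. Its entropy is therefore at most $\log n_0$.

\underline{Hyperbolicity and pressure}. Consider a normal Jacobi field $(Y,Y')$
along a trapped ray. The passage through a ball acts by a bounded matrix. Its block
$Y\mapsto Y'$ is $\p_\eta\omega'$, which has a uniformly bounded inverse. The flight
to the next ball leaves $Y'$ unchanged and adds $\ell'Y'$ to $Y$, with $\ell'$
comparable to $\ell$. So for large $\ell$ the cone $|Y'|\le\ell^{-1/2}|Y|$, taken on
arrival, is mapped strictly into itself, and on it $|Y|$ is multiplied by at least
$c\ell$. The same holds backward in time. By the cone criterion
\cite[Corollary 6.4.8]{KH}, $\cK_1$ is hyperbolic, and the unstable Jacobian is on
average at least $c\ell$ per visit.

The field $b_0$ in (\ref{bu}) is supported in the balls and bounded independently of
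$\ell$. Hence $\beta_0$ has integral at most $C$ per visit. By Abramov's formula,
the expression in braces in (\ref{pressure}) is at most
$$
\frac{\log n_0+C-\frac12\log(c\ell)}{\bar\tau},
$$
where $\bar\tau\le C\ell$ is the mean time between visits. So ${\rm Pr}<0$ for
large $\ell$. Finally, a hyperbolic closed orbit persists under small perturbations
of the metric, so all data near $u_0$ have closed geodesics. The proposition now
follows from Theorem \ref{main}.

\end{document}
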